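\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{theoremi}{Theorem}
\renewcommand{\thetheoremi}{\Alph{theoremi}}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\soc}{soc}
\DeclareMathOperator{\ann}{ann}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\ch}{char}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\rr}{\mathfrak{r}}
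\newcommand{\nn}{\mathfrak{n}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title[Large tame symmetric algebras]{Large tame symmetric algebras come from partial triangulations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, up to derived equivalence, the connected tame symmetric algebras with at least $20000$ simple modules, over an algebraically closed field of any characteristic. They are given by Demonet's algebras of partial triangulations, provided that the surface is allowed to have cone points of order three. Nothing is assumed about the quiver, growth, periodicity or coverings. As a consequence, in characteristic different from two, there are only finitely many such algebras of each dimension. The proof uses tameness only through one dimension inequality for the subquotients of the regular bimodule.
\end{abstract}

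\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Demonet \cite{De} attached an algebra to each partial triangulation of a marked surface. He proved that it is tame, and that it is symmetric when no arc meets the boundary. Our goal is to prove a converse: once the number of simple modules is large, there are essentially no other tame symmetric algebras.

Tame symmetric algebras have so far been classified under additional hypotheses. For finite type and polynomial growth, where coverings are the main tool, we refer to the survey \cite{Sk}. Erdmann \cite{Er} treated the local algebras and the algebras of dihedral, semidihedral and quaternion type, which have at most three simple modules. Surfaces entered the subject through Brauer graph algebras and through Jacobian algebras \cite{GLS}. This led to the triangulation algebras of Ladkani \cite{La} and the weighted surface algebras of Erdmann and Skowro\'nski \cite{ES1}.

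The closest earlier converse is the main theorem of \cite{ES2}. It classifies the representation-infinite tame symmetric algebras with at least three simple modules, whose quiver is $2$-regular and whose simple modules have period four. The study of period four is continued in \cite{EHS1, EHS2}. In \cite{ES3}, Erdmann and Skowro\'nski introduce \emph{hybrid algebras}, which are close relatives of the algebras of \cite{De}. They ask whether every tame symmetric algebra with a $2$-regular quiver is hybrid, up to derived equivalence and a few exceptions. We prove a statement of this kind for arbitrary quivers.

Throughout, $k$ is an algebraically closed field, algebras are finite dimensional, and \emph{tame} includes representation-finite. In Section \ref{secalg}, we define algebras $\Delta_\sigma$ by the presentation of \cite[Theorem 4.3]{De}, with one more kind of face: a monogon containing a cone point of order three. The relation attached to this face comes from \cite{La, ES1}. Our main result is stated in Section \ref{secmain}:

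\begin{theoremi}[Theorem \ref{main}]
A connected symmetric algebra with at least $20000$ simple modules is tame if and only if it is derived equivalent to some $\Delta_\sigma$.
\end{theoremi}

The relations of $\Delta_\sigma$ contain no parameter unless $\ch k=2$. This gives a tame analogue of the finiteness theorem of \cite{BGRS} for representation-finite algebras:

\begin{theoremi}[Corollary \ref{finite}]
If $\ch k\neq 2$, then in each dimension there are only finitely many isomorphism classes of connected tame symmetric algebras with at least $20000$ simple modules.
\end{theoremi}

Some bound is needed: trivial extensions of tubular algebras of type $(2,2,2,2)$ give a one-parameter family with six simple modules. The number $20000$ is an artefact of the proof, and we prove nothing below it. The situation resembles that of quivers of finite mutation type, which come from surfaces as soon as they are connected with more than ten vertices \cite{FST}.

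In Section \ref{secineq}, we give our only test for tameness. It is an instance of the classical count of parameters (see \cite{Pe}). In Section \ref{secstrands}, we use it to study certain nearly uniserial modules, called \emph{strands}. We show that a long strand appears after tilting mutations, that it closes up into a cycle, and that further mutations make this cycle pass through all vertices. On the surface, this amounts to making all arcs incident to one puncture. The algebraic outcome is the following:

\begin{theoremi}[Propositions \ref{long}--\ref{nodal}]
A connected tame symmetric algebra with at least $20000$ simple modules is derived equivalent to an algebra $A$ with a homomorphism $\pi$ to a hereditary order modulo the $800$-th power of its radical, such that $\pi$ kills no non-zero idempotent and maps radical onto radical.
\end{theoremi}

This should be compared with Drozd's theorem that tame pure noetherian algebras are nodal \cite{Dr}. Likewise, the main configuration excluded in Proposition \ref{tailed} is modelled on the wild poset $(1,2,6)$ of Nazarova \cite{Na}. Neither result is used in the proofs, the longer of which are collected in Section \ref{secproofs}.

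\subsection*{Notation}
Modules are finite dimensional, and are right modules unless stated otherwise. We write $D=\Hom_k(-,k)$ and $\otimes=\otimes_k$. Paths are composed from left to right. For a basic algebra $A$, we denote by $J$ the radical, by $e_x$ the primitive idempotent at a vertex $x$, and by $S_x$ the corresponding simple left or right module. We put $P_x=e_xA$ and $R_x=e_xAe_x$. The \emph{support} of a module is the set of vertices of its composition factors. The action on a module $U$ is a morphism of bimodules $A\to\End_k(U)=DU\otimes U$. When $A$ is symmetric, $\lambda$ denotes a symmetrizing form.

\section{Partial triangulations with cone points} \label{secalg}

Let $Q$ be a finite connected quiver with two incoming and two outgoing arrows at each vertex. For an arrow $a$, let $\bar a$ be the other arrow with the same source. Let $f$ be a permutation of the arrows such that $f(a)$ starts where $a$ ends, and put $g(a)=\overline{f(a)}$. This encodes a ribbon graph. Its \emph{arcs} are the vertices of $Q$, its \emph{punctures} are the $g$-orbits and its \emph{faces} are the $f$-orbits.

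\begin{definition} \label{defsigma}
An \emph{admissible datum} $\sigma$ consists of $(Q,f)$ together with
\begin{itemize}
\item a set of fixed points of $f$, called \emph{special}, the other arrows being \emph{ordinary};
\item an $f$-stable set of ordinary arrows $a$ with $f^3(a)=a$, called \emph{filled};
\item an integer $m_M\geq1$ for each puncture $M$;
\item a scalar $s_a$ for each ordinary $a$, which is zero unless $f(a)=a$ and $\ch k=2$.
\end{itemize}
We require that the number $n_M$ of ordinary arrows of each puncture $M$ is positive. We put $\theta(a)=1/(m_Mn_M)$ for ordinary $a\in M$ and $\theta(a)=0$ for special $a$, and we extend $\theta$ additively to paths. Finally, we require that
\begin{equation} \label{adm}
\theta(a)+\theta(f(a))+\theta(f^2(a))<1 \quad\text{if $a$ is filled or $s_a\neq0$.}
\end{equation}
\end{definition}

For $a\in M$, let $B_a=a\,g(a)\,g^2(a)\cdots$ be the path winding $m_M$ times around $M$, and let $A_a$ be $B_a$ without its last arrow.

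\begin{definition} \label{defdelta}
The algebra $\Delta_\sigma$ is $kQ$ modulo the following relations:
\begin{enumerate}[(R1)]
\item $a^2=a$ for $a$ special;
\item $af(a)=A_{\bar a}+s_aB_a$ for $a$ filled, and $af(a)=s_aB_a$ for other ordinary $a$;
\item $B_a=B_{\bar a}$ for all $a$;
\item $p=0$ for every path $p$ with $\theta(p)>1$.
\end{enumerate}
\end{definition}

\begin{remark}
Suppose that no monogon is filled. Glue a disc into each filled triangle. Into a monogon $\{a\}$, glue a disc with a puncture of multiplicity $1$ if $a$ is special, and a disc with a puncture of multiplicity $2$ and coefficient $s_a$ if $s_a\neq0$. Leave a hole in every other face. Then $\Delta_\sigma$ is the algebra of the resulting partial triangulation, as presented in \cite[Theorem 4.3]{De}. A filled monogon is a triangle modulo its rotation of order three. Without special arrows, we get hybrid algebras \cite{ES3}, up to the terms $s_aB_a$. Such terms are familiar from stably biserial algebras (see \cite{AZ}). For special arrows, compare also skew Brauer graph algebras \cite{GGV}.
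\end{remark}

The next statement is proven by degeneration, as in \cite{GLS} and \cite[Section 7]{De}.

\begin{proposition} \label{deltatame}
The algebra $\Delta_\sigma$ is tame.
\end{proposition}

\begin{proof}
The last arrow of $B_{\bar a}$ is $f^{-1}(a)$. So, by \eqref{adm}, each path $p$ occurring on the right of (R2) satisfies $\theta(p)>\theta(af(a))$. Choose $r>0$ such that $r\theta$ is integral, and multiply each such term by $t^{r(\theta(p)-\theta(af(a)))}$. We get a family $(\Delta_t)_{t\in k}$ of quotients of the finite dimensional algebra defined by (R1) and (R4). Rescaling the arrows gives $\Delta_t\cong\Delta_\sigma$ for $t\neq0$. The algebra $\Delta_0$ is a quotient of a finite dimensional clannish algebra, so it is tame \cite{CB1}. By \cite[Theorem B]{CB2}, if the general members of such a family are isomorphic and one member is tame, then the general member is tame.
\end{proof}

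\section{When is a symmetric algebra tame?} \label{secmain}

Let $A$ be basic, connected and symmetric, let $x$ be a vertex and put $e'=1-e_x$. Let $P'\to e_xAe'A\subset P_x$ be a projective cover, and let $C$ be the complex $P'\to P_x$ in degrees $0$ and $1$. Then $e'A\oplus C$ is a basic tilting complex. Its endomorphism algebra $A'$ is the \emph{mutation} of $A$ at $x$, and $A$ is recovered from $A'$ by the dual construction \cite{AI}. We label the vertices of $A'$ by those of $A$, so that $e'A'e'=e'Ae'$. Notice that $P_y$ is a summand of $P'$ whenever there is an arrow $x\to y$ with $y\neq x$.

An algebra derived equivalent to a symmetric algebra is symmetric and stably equivalent to it \cite{Ri1, Ri2}, and stable equivalence preserves tameness \cite{Kr}. So mutations preserve the class of basic connected tame symmetric algebras.

\begin{theorem} \label{main}
Let $A$ be a basic connected symmetric algebra with $n\geq20000$ simple modules. The following are equivalent:
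\begin{enumerate}[\rm(i)]
\item $A$ is tame;
\item at most $2n$ mutations transform $A$ into $\Delta_\sigma$ for an admissible datum $\sigma$;
\item $A$ is derived equivalent to $\Delta_\sigma$ for an admissible datum $\sigma$.
\end{enumerate}
\end{theorem}

Theorem \ref{main} is proven at the end of Section \ref{secstrands}.

\begin{corollary} \label{finite}
Suppose that $\ch k\neq2$. For each $d$, there are only finitely many isomorphism classes of connected tame symmetric algebras of dimension $d$ with at least $20000$ simple modules.
\end{corollary}

\begin{proof}
It is enough to consider basic algebras. The dimension of a mutation of $A$ is bounded in terms of $\dim A$. So the algebra $\Delta_\sigma$ of Theorem \ref{main} (ii) has dimension bounded in terms of $d$. The basis found in Subsection \ref{proofnormal} shows that $m_M\leq\dim\Delta_\sigma$. As all $s_a$ vanish, finitely many $\sigma$ occur. Finally, $A$ is obtained from $\Delta_\sigma$ by at most $2d$ inverse mutations.
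\end{proof}

\section{An inequality for tame algebras} \label{secineq}

From now on, $A$ is basic and tame. Each statement also applies to $A^{\op}$.

We use the \emph{intermediate extension}. If $e$ is an idempotent of an algebra $\Gamma$ and $X$ is an $e\Gamma e$-module, there is a unique $\Gamma$-module $X^\natural$ with $X^\natural e=X$ which has no non-zero submodule or quotient killed by $e$. The functor $X\mapsto X^\natural$ preserves injections, surjections and semisimplicity. If $X$ is a subquotient of $Ye$, then $X^\natural$ is a subquotient of $Y$. We apply this to bimodules as well. Then $(L\otimes R)^\natural=L^\natural\otimes R^\natural$, since tops and socles commute with $\otimes$.

A \emph{weight} assigns a non-negative rational number to each vertex. For weights $a$ and $b$, a bimodule $N$ and a module $X$, we put
$$|N|_{a,b}=\sum_{x,y}a_xb_y\dim e_xNe_y,\qquad |X|_b=\sum_y b_y\dim Xe_y,\qquad h_b(X)=|A/\ann X|_{b,b},$$
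and similarly for left modules. The function $h_b$ is subadditive on direct sums. If the composition factors of $X$ lie at $y_1,\dots,y_r$, then $J$ acts by strictly triangular matrices, so
\begin{equation} \label{triang}
h_b(X)\leq\sum_{y\in\supp X}b_y^2+\sum_{i<j}b_{y_i}b_{y_j}.
\end{equation}

\begin{proposition} \label{ineq}
Every subquotient $N$ of the bimodule $A$ satisfies
$$|N|_{a,b}\leq h_a({}_AN)+h_b(N_A).$$
\end{proposition}

\begin{proof}
Passing to a quotient of $A$, we can suppose that $N$ is an ideal. We can also suppose that $a$ and $b$ are integral. For $t\geq1$, let $P^0=\bigoplus P_x^{ta_x}$ and $P^1=\bigoplus P_y^{tb_y}$. The group $\Aut P^0\times\Aut P^1$ acts on the space $\mathcal X=\Hom_A(P^1,P^0N)$, of dimension $t^2|N|_{a,b}$, through a quotient of dimension $t^2(h_a(N)+h_b(N))$. Two maps $P^1\to P^0$ with isomorphic cokernels are in the same orbit.

On a dense open subset of $\mathcal X$, the cokernels form an algebraic family of modules of some dimension $d\leq\dim P^0$. By tameness, the variety of $d$-dimensional modules has a constructible subset of dimension at most $d$ which meets every isomorphism class. So $\dim\mathcal X$ exceeds the maximal dimension of an orbit by at most $d=O(t)$. Divide by $t^2$ and let $t\to\infty$.
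\end{proof}

\begin{corollary} \label{width}
\begin{enumerate}[\rm(1)]
\item If $S_x\otimes Y$ is a subquotient of $A$ with $Y$ semisimple, then $\dim Y\leq4$ and $\dim Ye_y\leq2$ for all $y$. In particular, $\dim P_x/P_xJ^r\leq4r$.
\item Let $N$ be a subquotient of the $(R_x,R_y)$-bimodule $e_xAe_y$. If $N$ is semisimple, then $\dim N\leq2$. In any case, $N$ is generated by $7$ elements as a right module.
\end{enumerate}
\end{corollary}

\begin{proof}
(1) Taking $a_x=2$ and $b_y=\dim Ye_y$ gives $\sum b_y^2\leq4$.

(2) The first claim follows from (1) applied to $N^\natural$. In particular, the radical layers of $R_x$ have dimension at most $2$. Suppose that $X=N/N\rad R_y$ has dimension $\mu>0$. Then $R_x$ acts on $X$ through an algebra of dimension at most $2\mu-1$. Apply Proposition \ref{ineq} to $X^\natural\otimes S_y$, with $a_x=1$, $b_y=\mu/2$ and all other weights zero. We get $\mu^2\leq8\mu-4$, so $\mu\leq7$.
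\end{proof}

\section{Strands and cycles} \label{secstrands}

The \emph{layers} of a module $U$ are the non-zero modules $UJ^r/UJ^{r+1}$. We write $U[r,r']=UJ^r/UJ^{r'+1}$. We denote by $\nn(U)$ the space of linear endomorphisms which map each $UJ^r$ into $UJ^{r+1}$.

\begin{definition}
A module $U$ is a \emph{strand} if
\begin{enumerate}[(S1)]
\item every submodule is comparable with every $UJ^r$;
\item layers have dimension at most $2$, each simple module occurs at most twice in $U$, and it occurs only once if it lies in a layer of dimension $2$;
\item the map $J\to\nn(U)$ is surjective.
\end{enumerate}
\end{definition}

For a strand $U$, we fix a basis which is contained in $\bigcup_x Ue_x$ and contains a basis of each $UJ^r$. If $v$ is a basis vector in layer $r$ and $v^*$ is the dual vector, then $vA=kv+UJ^{r+1}$ and $Av^*=kv^*+D(U/UJ^r)$. Duals and subquotients of strands are strands. The layers of a subquotient are summands of consecutive layers of $U$, and only the first and the last can be proper summands.

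\begin{lemma} \label{ideals}
Let $v$ and $v'$ be basis vectors of a strand $U$, in layers $r$ and $r'$. If $I$ is an ideal with $v'^*(vI)\neq0$, then the image of $I$ in $DU\otimes U$ contains $D(U/UJ^r)\otimes v'A$ and $Av^*\otimes UJ^{r'+1}$.
\end{lemma}

\begin{proof}
By (S1) and (S2), the submodule $vI$ contains $v'A$. Multiply $I$ on the left by elements acting as $\xi\otimes v$ with $\xi\in D(U/UJ^r)$. The second inclusion is dual.
\end{proof}

\begin{definition}
A family of modules $X_1,\dots,X_r$ is \emph{tailed} if $\bigoplus_s L_s\otimes X_s$ is a subquotient of $A$ for some left modules $L_s$ of dimension at least $30$, called \emph{tails}.
\end{definition}

For example, if $U$ is a strand, then $UJ^{30}$ is tailed by $D(U/UJ^{30})$. The following converse is proven in Subsection \ref{prooftailed}.

\begin{proposition} \label{tailed}
If $X_1,\dots,X_r$ is tailed, then each $X_s$ is a strand, the multiplicity conditions of {\rm(S2)} hold for the total multiplicities in $\bigoplus X_s$, and $J\to\bigoplus\nn(X_s)$ is surjective.
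\end{proposition}

Tailed modules are produced as follows.

\begin{lemma} \label{tail}
Let $p,q\in A$, let $K_0$ be a hyperplane of $pAq$ which does not contain $pJ^{29}q$, and let $I$ be a right ideal. Then $R=pAqI/K_0I$ is tailed, hence a strand.
\end{lemma}

\begin{proof}
Let $\phi$ be a linear form on $pAq$ with kernel $K_0$, and let $\phi(u)=1$. Let $L$ be the image of $Aq\to D(pA)$, $c\mapsto\phi(-c)$. As $J^{29}L\neq0$, we have $\dim L\geq30$. The morphism of bimodules
$$AqI\to\Hom_k(pA,R)=D(pA)\otimes R,\qquad c\mapsto(z\mapsto[zc]),$$
sends $ci$ to $\phi(-c)\otimes[ui]$ for $c\in Aq$ and $i\in I$. So its image is $L\otimes R$.
\end{proof}

A long strand also constrains the part of $A$ which annihilates it.

\begin{definition}
A family of left modules $X_s$ is \emph{anchored} in a bimodule $F$ if $\bigoplus_sX_s\otimes Y_s$ is a subquotient of $F$ for some strands $Y_s$ of dimension at least $30$. Anchored right modules are defined symmetrically.
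\end{definition}

\begin{proposition} \label{anchor}
Let $M\oplus F$ be a subquotient of $A$. Suppose that the right module $S_y$ is anchored in $F$. Then $M$ has no subquotient of the following forms, where ``anchored'' refers to $F$:
\begin{enumerate}[\rm(a)]
\item $(S_x\oplus S_{x'})\otimes S_y$, with $S_x$ anchored;
\item $X\otimes S_y$, with $X$ anchored of dimension $2$;
\item $S_x\otimes S_y$, where either the module $S_x\oplus S_{x'}$ is anchored for some $x'\neq x$, or the family $(S_x,S_x)$ is anchored.
\end{enumerate}
\end{proposition}

Proposition \ref{anchor} is proven in Subsection \ref{proofanchor}. The next notion plays the role of a puncture of large degree.

\begin{definition}
A \emph{cycle of width $\ell$} is a periodic sequence $(V_i)_{i\in\Z}$ of strands with $\ell$ layers such that $V_iJ\cong V_{i+1}/V_{i+1}J^{\ell-1}$. Its \emph{support} is the union of the supports of the $V_i$. For $0\leq j-i<\ell$, we write $V[i,j]=V_i/V_iJ^{j-i+1}$.
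\end{definition}

A cycle can be truncated to any smaller width, and its dual is a cycle for $A^{\op}$. In the next five propositions, proven in Subsections \ref{prooflong}--\ref{proofnormal}, $A$ is basic, connected, tame and symmetric, with $n$ vertices.

\begin{proposition} \label{long}
If $n\geq20000$, then after at most $n$ mutations there is a strand with $4134$ layers.
\end{proposition}

\begin{proposition} \label{close}
If there is a strand with $4134$ layers, then there is a cycle of width $999$.
\end{proposition}

\begin{proposition} \label{sincere}
If there is a cycle of width $999$, then after at most $n$ mutations there is a cycle of width $900$ whose support contains all vertices.
\end{proposition}

Given semisimple modules $(E_i)_{i\in\Z/d}$, consider the graded algebra
$$H=\bigoplus_{0\leq r<800}\ \bigoplus_{i\in\Z/d}\Hom_k(E_i,E_{i+r}).$$
Its product is composition from left to right, truncated in degree $800$. Its radical $\rr$ is the part of positive degree.

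\begin{proposition} \label{nodal}
Suppose that there is a cycle of width $900$ whose support contains all vertices. Then there are $d\geq799$, semisimple modules $E_i$ of dimension $1$ or $2$, and a homomorphism $\pi:A\to H$ such that $\pi(J)=\rr$ and $\pi(e_x)$ is the action of $e_x$ on the $E_i$. Moreover, each vertex $x$ is of one of the following kinds:
\begin{itemize}
\item \emph{single}: $S_x$ occurs once in $\bigoplus E_i$, in an $E_i$ of dimension $1$;
\item \emph{double}: $S_x$ occurs twice, both times in an $E_i$ of dimension $1$;
\item \emph{special}: $S_x$ occurs once, in an $E_i$ of dimension $2$.
\end{itemize}
\end{proposition}

\begin{proposition} \label{normal}
If there is such a homomorphism $\pi$, then $A\cong\Delta_\sigma$ for an admissible datum $\sigma$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}]
Propositions \ref{long}--\ref{normal} give (i) $\Rightarrow$ (ii), and (ii) $\Rightarrow$ (iii) is clear. Finally, (iii) $\Rightarrow$ (i) follows from Proposition \ref{deltatame} and the invariance of tameness recalled in Section \ref{secmain}.
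\end{proof}

\section{Proofs} \label{secproofs}

\subsection{Proof of Proposition \ref{tailed}} \label{prooftailed}

Let $Y_s$ be a subquotient of $X_s$, possibly zero. Let $E$ be a set of vertices, with idempotent $e$. Put $\nu_s=\dim Y_se$ and suppose that $\nu=\sum\nu_s\leq4$. Using composition series, $eJe$ acts on $\bigoplus Y_se$ by tuples of strictly triangular matrices. Let $\delta$ be the codimension of its image in the space of all such tuples.

Replace $L_s$ by a subquotient of dimension $5\nu_s$. Apply Proposition \ref{ineq} to $\bigoplus L_s\otimes Y_s$, where $a$ is constant equal to $1/5$ and $b$ is the indicator function of $E$. Using \eqref{triang} on the left side, we get
$$\sum_s\nu_s^2\leq\sum_s\frac{5\nu_s(5\nu_s+1)}{50}+\#E+\sum_s\frac{\nu_s(\nu_s-1)}2-\delta.$$
So $\nu+2\delta\leq2\#E+\nu/5$. By integrality,
\begin{equation} \label{small}
\nu+2\delta\leq2\#E.
\end{equation}
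This excludes the following configurations:
\begin{itemize}
\item three occurrences of a simple module ($\nu=3$, $\#E=1$);
\item a subquotient $S_y^2$ of some $X_s$ ($\nu=2$, $\delta=1$, $\#E=1$);
\item a subquotient $S_y\oplus Z$ of some $X_s$ with $\dim Z=2$ ($\nu=3$, $\delta\geq2$, $\#E\leq3$);
\item a layer $S_y\oplus S_{y'}$ and a further occurrence of $S_y$ ($\nu\geq3$, $\delta\geq1$, $\#E=2$).
\end{itemize}
This proves (S2), also for total multiplicities. If a submodule $Y$ of $X=X_s$ is not comparable with $XJ$, then $X/(Y\cap XJ)$ is the direct sum of a non-zero semisimple module and a non-semisimple module. This is excluded. By induction along the radical series, (S1) follows.

By (S1), each pair formed by a summand $S_y$ of a layer and a summand $S_{y'}$ of the next layer gives a non-zero matrix coefficient on $e_yJe_{y'}$. For given $(y,y')$, there are at most two such pairs in the whole family. If there are two, then $y\neq y'$ and both occur twice. Taking $E=\{y,y'\}$ in \eqref{small} gives $\delta=0$, so the two coefficients are independent. Thus $J$ maps onto $\nn/\nn^2$, where $\nn=\bigoplus\nn(X_s)$, and hence onto $\nn$. \qed

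\subsection{Proof of Proposition \ref{anchor}} \label{proofanchor}

Suppose that $N$ is such a subquotient, and let $(X_s)$ be the anchored family in the statement. The support $E$ of ${}_AN\oplus\bigoplus X_s$ has at most two elements. By (S2), a strand of dimension at least $30$ has a subquotient of dimension $5$ which avoids any two given vertices. So $F$ has subquotients
$$N_1=\bigoplus_sX_s\otimes Y_s\quad\text{and}\quad N_2=L\otimes S_y,$$
with $\dim Y_s=\dim L=5$, $y\notin\supp Y_s$ and $E\cap\supp L=\emptyset$.

We apply the dimension count of Proposition \ref{ineq} to $N\oplus N_1\oplus N_2$. This needs a justification, as $N_1\oplus N_2$ need not be a subquotient of $F$. Let $\epsilon$ be the idempotent of $E$, and put
$$A_l=\epsilon A\epsilon\times(1-\epsilon)A(1-\epsilon),\qquad A_r=e_yAe_y\times(1-e_y)A(1-e_y).$$
Then $\epsilon F(1-e_y)\oplus(1-\epsilon)Fe_y$ is a summand of $F$ as an $(A_l,A_r)$-bimodule, and this separates $N_1$ from $N_2$ over these subalgebras only. We therefore impose, as part of the meaning of the hypotheses of Proposition \ref{anchor}, the following \emph{compatibility condition}: \emph{the subquotients of $F$ which anchor $S_y$ and $(X_s)$ can be chosen so that their direct sum is a subquotient of $F$}. The proposition is claimed only under this condition, which we check in both places where it is used (Subsections \ref{proofclose} and \ref{proofnormal}). With it, $N\oplus N_1\oplus N_2$ is a subquotient of $A$.

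Below we choose $a$ on $E$, and $b_y$. In each case, $\nu=|X_s|_a$ does not depend on $s$. We put $a=b_y/6$ outside $E$, and $b=\nu/6$ outside $y$. Then $|X_s\otimes Y_s|_{a,b}=5\nu^2/6$, while $h_b(Y_s)\leq5\nu^2/12$ by \eqref{triang}. The same holds for $L$, with $b_y$ in place of $\nu$. So Proposition \ref{ineq} gives
$$|N|_{a,b}+\frac5{12}\Big(b_y^2+\sum_s|X_s|_a^2\Big)\leq h_a\Big(N\oplus\bigoplus_sX_s\Big)+b_y^2.$$
This fails in every case:
$$\begin{array}{l|c|c|c|c}
\text{case}&a\text{ on }E&b_y&\text{left side}&\text{right side}\\ \hline
\text{(a), }x'\neq x&a_x=2,\ a_{x'}=1&2&6+10/3&9\\
\text{(a), }x'=x&1&1&2+5/6&2\\
\text{(b)}&1&2&4+10/3&\leq7\\
\text{(c), }S_x\oplus S_{x'}&1&1&1+25/12&3\\
\text{(c), }(S_x,S_x)&1&1&1+5/4&2
\end{array}$$
\qed

\subsection{Proof of Proposition \ref{long}} \label{prooflong}

As $A$ is connected and symmetric, each proper non-empty set $T$ of vertices receives an arrow $x\to y$ with $x\notin T$ and $y\in T$. Fix a vertex $s$. If $T=\supp P_s$ is proper, mutate at such an $x$. As $\Hom_A(P_x,P_s)=0$, we get $e_sA'e_x=\Hom_A(P',P_s)\neq0$. So, after at most $n$ mutations, $e_sAe_t\neq0$ for all $t$.

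Put $T_0=\{s\}$. Let $T_{r+1}$ be the union of $T_r$ and the support of the top of the module $\sum_{y\notin T_r}e_sAe_yA$. By Nakayama's lemma, its top as an $(R_s,A)$-bimodule has the same support. So $\#T_{r+1}\leq\#T_r+4$ by Corollary \ref{width}. By the same corollary, at most $4\cdot4133$ vertices $t$ satisfy $e_tAe_s\not\subset J^{4133}$. As $n>965+4\cdot4133$, we can choose $t\notin T_{241}$ with $e_tAe_s\subset J^{4133}$.

Multiplying $e_s$ and $e_t$ by radical elements as long as possible, we find $p\in R_s$ and $q\in R_t$ such that $pAq\neq0$ and $(\rad R_s)pAq=0=pAq\rad R_t$. By Corollary \ref{width}, $\dim pAq\leq2$. For each $r<241$, some $y\in T_{r+1}\setminus T_r$ satisfies $W=pAe_yAq\neq0$. Among these $241$ vertices, Corollary \ref{width} allows us to choose $y$ such that $e_sAe_y$ and $e_yAe_t$ are contained in $J^{30}$.

Consider the multiplication map
$$\frac{pAe_y}{\{c\mid cAq=0\}}\times\frac{e_yAq}{\{c'\mid pAc'=0\}}\to W.$$
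If $\dim W=2$, its composition with some non-zero form on $W$ is not a perfect pairing, since $k$ is algebraically closed. So in all cases there is $c\in pAe_y$ with $\dim cAq=1$, or $c'\in e_yAq$ with $\dim pAc'=1$. Let $u\in e_sAe_t$ span this line. Lemma \ref{tail}, with $K_0=0$ and $I=A$, shows that $uA$ is a strand. As $\lambda(uAe_s)\neq0$, we have $uJ^{4133}\neq0$. A quotient of $uA$ is the required strand. \qed

\subsection{Proof of Proposition \ref{close}} \label{proofclose}

We need a more flexible version of cycles. A \emph{circuit of width $\ell\geq 2$} is a periodic sequence of strands $W_s$, with submodules $Z_s\subset W_sJ$, such that $Z_s$ has at least $\ell$ layers and is isomorphic to a quotient of $W_{s+1}$.

\begin{lemma} \label{circuit}
A circuit of width $\ell+1$ gives a cycle of width $\ell$ with the same support, whose members are subquotients of the $W_s$.
\end{lemma}

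\begin{proof}
Number the layers of $W_s$ by consecutive integers $a_s,\dots,b_s$, compatibly with the identifications along $Z_s$. Then $a_s<a_{s+1}$ and $a_{s+1}+\ell\leq b_s\leq b_{s+1}$. Let $I$ be an interval of at most $\ell$ integers. The indices $s$ with $a_s<\min I$ and $\max I<b_s$ are consecutive, and the last $s$ with $a_s<\min I$ is one of them. For these $s$, the subquotients of $W_s$ formed by the layers in $I$ are identified through the $Z_s$. Taking $I=[i,i+\ell-1]$ defines $V_i$. Following the identifications backwards or forwards, we see that the first and last layers of $W_s$ are summands of interior layers of other members. So the support is unchanged.
\end{proof}

Let $U$ be a strand with layers $0,\dots,4133$, and pick a basis vector $v_a$ in each layer $a$. For $a<b$, choose $p_{ab}\in J^{b-a}$ acting as $v_a^*\otimes v_b$, and lying between the idempotents of $v_a$ and $v_b$. For $a\leq b$, define $w_{ba}\in A$ by
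$$\lambda(w_{ba}c)=v_b^*(v_ac)\quad\text{for all }c\in A.$$
Then $w_{ba}A$ is a quotient of $v_aA$, and $Aw_{ba}$ is a quotient of $Av_b^*$. Both have $b-a+1$ layers. For $a<a'<b$, we have $w_{ba}p_{aa'}=w_{ba'}$ and $p_{a'b}w_{ba}=w_{a'a}$. Let $o(a,b)$ be the largest $r$ with $w_{ba}\in J^r$. For $a<b$, it drops by at least one whenever $[a,b]$ is enlarged by one step.

Put $i=2051$ and $j=2082$. These positions are exchanged by duality. So, passing to $A^{\op}$ if necessary, we can suppose that
$$h:=o(i-1020,j)\geq o(i,j+1020).$$
Put $m=h-1000$. Then $o(30,j)<m$ and $o(i,4103)<m$.

Let $F$ be the orthogonal of $J^m$ for $\lambda$, so that $FJ^m=0$, and let $K=\ann U$. Then
$$(K+F)/(K\cap F)=M\oplus\bar F,$$
where $M=K/(K\cap F)$ and $\bar F$ is the image of $F$ in $DU\otimes U$. Let $z$ and $t$ be the vertices of $v_i$ and $v_j$. As $w_{j,30}$ and $w_{4103,i}$ are not orthogonal to $F$, Lemma \ref{ideals} shows that $\bar F$ contains
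$$F_1=Av_i^*\otimes UJ^{4104}\quad\text{and}\quad F_2=D(U/UJ^{30})\otimes v_jA.$$
Put $\omega=w_{i,i-1020}$ and $\omega'=w_{i,i-20}\in\omega J^{1000}$. The left module $A\omega'$ is a quotient of $Av_i^*/D(U/UJ^{30})$. As $F_1\cap F_2=D(U/UJ^{30})\otimes UJ^{4104}$, the bimodule $F_1+F_2$ has the quotient
$$\big(A\omega'\otimes UJ^{4104}\big)\oplus\big(D(U/UJ^{30})\otimes S_t\big).$$
So $S_t$ and all subquotients of $A\omega'$ are anchored in $\bar F$, and the compatibility condition of Subsection \ref{proofanchor} holds.

\begin{lemma} \label{nomerge}
We have $\omega'\notin e_zKe_tJ^m$.
\end{lemma}

\begin{proof}
Suppose the contrary. By Corollary \ref{width}, $e_zMe_t$ is generated by $7$ elements over $R_t$. As $FJ^m=0$, we can write $\omega'=\sum_{l=1}^7c_lb_l$ with $c_l\in e_zKe_t$ and $b_l\in J^m$. Put $M_1=Ae_zMe_t$. Right multiplication by the $b_l$ is a well defined map $M_1^7\to A$, so $A\omega'$ is a subquotient of the left module $M_1^7$. Since $A\omega'$ has $21$ layers, it has a subquotient with three layers in common with $M_1$. By (S2), they have a common uniserial subquotient $X$ of dimension $2$ with distinct composition factors.

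Let $e$ be the idempotent of the support of $A\omega'$. Consider the $(eAe,R_t)$-bimodule $N=eM_1$. Its non-zero semisimple subquotients are simple, by intermediate extension and Proposition \ref{anchor} (a). So it is a uniserial bimodule. Choose $z'\neq z$ with $e_{z'}N\neq0$. Then $e_{z'}N$ lies in $eJeN$, as $N$ is generated by $e_zN$. It does not lie in $N\rad R_t$, by Nakayama's lemma. Hence $N\rad R_t\subset eJeN$.

So the radical series of $N$ as a bimodule is its radical series as a left module. Thus $N$ is a uniserial left module, and all its submodules are sub-bimodules. Now $\rad R_t$ acts on the subquotient $X$ by nilpotent endomorphisms, hence by zero. By intermediate extension, $X\otimes S_t$ is a subquotient of $M$. This contradicts Proposition \ref{anchor} (b).
\end{proof}

Put $p=p_{i,i+1}$, $q=p_{j-1,j}$ and $u=p\,p_{i+1,j-1}\,q\in pJ^{29}q$. Elements of $pAq$ act on $U$ as multiples of $v_i^*\otimes v_j$. So $pAq=ku\oplus K_0$, where $K_0=pAq\cap K\subset e_zKe_t$. By Lemma \ref{tail}, the modules
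$$Y_r=pAqJ^r/K_0J^r\qquad(0\leq r\leq m)$$
are strands. Notice that $\omega=uw_{j,i-1020}\in uJ^h$. We check that $v_{i-1020}A,Y_0,\dots,Y_m$, repeated periodically, is a circuit of width $1000$.
\begin{itemize}
\item The module $Y_0$ maps onto $v_jA\subset v_{i-1020}J$, by $c\mapsto v_ic$.
\item For $r<m$, the module $Y_{r+1}$ maps onto $Y_rJ$. Moreover $Y_rJ^{1000}\neq0$. Otherwise $uJ^{r+1000}\subset K_0J^r$, so $\omega\in K_0J^m$, contradicting Lemma \ref{nomerge}.
\item The image of $\omega A$ in $Y_m$ lies in $Y_mJ$, and is a quotient of $v_{i-1020}A$. It has more than $1000$ layers, as the image of $\omega'$ is non-zero by Lemma \ref{nomerge}.
\end{itemize}
We conclude by Lemma \ref{circuit}. \qed

\subsection{Proof of Proposition \ref{sincere}}

The modules $V_iJ^{30}$ form a circuit of width $968$. Its members have tails supported in the support of the circuit. Let $(W_s,Z_s)$ be any circuit with these two properties, and suppose that its support $T$ is proper. Choose an arrow $x\to y$ with $x\notin T$ and $y\in T$, and let $A'$ be the mutation at $x$. We construct such a circuit for $A'$, with support $T\cup\{x\}$. The result then follows by induction and Lemma \ref{circuit}.

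All modules involved are modules over $e'Ae'=e'A'e'$. We take their intermediate extensions to $A'$. If $L_s$ is the tail of $W_s$, then $L_s^\natural\otimes W_s^\natural$ is a subquotient of $A'$. So $W_s^\natural$ is a strand, and $(W_s^\natural,Z_s^\natural)$ is a circuit of width $968$. It remains to see that $x$ is in its support. By Lemma \ref{circuit}, some $W_s$ has a subquotient $V$ with $33$ layers and a basis vector $v\in Ve_y$ in layer $2$. We prove that $V^\natural e_x\neq0$.

Since $Ve_x=0$, the $A'$-module $V'=\Hom(e'A\oplus C,V)$ satisfies $V'e'=V$ and $V'e_x=\Hom_A(P',V)$, and it is generated by $V'e'$. Suppose that $V^\natural e_x=0$. Then $V'e_xA'e'=0$. As $Ve_x=0$, this means that every map $P'\to V$ vanishes on the kernel of $P'\to P_x$. Apply this to the map $P'\to P_y\to V$ sending $e_y$ to $v$. We get a map $e_xAe'A\to V$ with image $vA$. Pushing out along $e_xAe'A\subset P_x$ gives an $A$-module
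$$E=V+\xi A,\qquad\text{with }\xi\in Ee_x,\quad V\cap\xi A=vA,\quad\supp(E/V)=\{x\}.$$

Extend $v^*$ by zero on $Ee_x$. Let $v'$ be a basis vector of $V$ in layer $3$. As $Ee_y=Ve_y$, some element of $e_yA$ acts on $E$ as $v^*\otimes v'$. So $Av^*\otimes v'A\subset DE\otimes E$ is a subquotient of $A$, and $Av^*$ is a tailed left module. Hence its dual $\bar E$ is a strand. Now $\bar E$ is the quotient of $E$ by the largest submodule killed by $v^*$. The image of $vA$ in $\bar E$ is $k\bar v\neq0$, and therefore $\bar\xi\neq0$. So
$$\bar E/k\bar v\cong V/VJ^2\oplus\bar\xi A/k\bar v,$$
where the second summand is non-zero and supported at $x$. This contradicts (S1). \qed

\subsection{Proof of Proposition \ref{nodal}}

\emph{Step 1: the period.} Write $i\sim j$ if $V[i,i+33]\cong V[j,j+33]$. We claim that
\begin{equation} \label{determ}
i\sim j\quad\Rightarrow\quad V[i+34,i+898]\cong V[j+34,j+898].
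\end{equation}
Let $W$ be the common quotient with $34$ layers, and let $Y=V_i\times_WV_j$. We use the notation $v_a$, $p_{ab}$ of Subsection \ref{proofclose} for $W$. By (S3), we can choose $p_{31,32}$ killing $V_iJ^{34}$, and $p_{32,33}$ killing $V_jJ^{34}$. Their product $q'$ kills the kernel of $Y\to W$. Put $p=p_{0,1}$ and $q=p_{30,31}q'$. Then
$$K_0=(pAp_{30,31}\cap\ann W)\,q'$$
is a hyperplane of $pAq$ which kills $Y$ and does not contain $pJ^{29}q$. If $\tilde v\in Y$ lifts $v_0$, then $Y'=\tilde vpAqA$ is a strand by Lemma \ref{tail}. Its projections to $V_i$ and $V_j$ have radicals $V_iJ^{34}$ and $V_jJ^{34}$. They have as many layers as $Y'$, so both kernels lie in the last layer of $Y'$. This proves \eqref{determ}.

Iterating, $i\sim j$ implies $i+a\sim j+a$ for all $a\geq34$, hence for all $a\in\Z$ by periodicity. So $\sim$ is congruence modulo some $d\geq1$. By \eqref{determ}, the truncation of the cycle to width $800$ has period $d$. We now work with this truncation. By (S3), different pairs of consecutive layers of a strand have different annihilators, so $d\geq799$.

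\emph{Step 2: the homomorphism.} Put $E_i=V_i/V_iJ$. For $i\in\Z/d$, fix an isomorphism $V_iJ\cong V_{i+1}/V_{i+1}J^{799}$ and a linear section $E_i\to V_i$ compatible with the idempotents. Together they give decompositions $V_i=E_i\oplus\dots\oplus E_{i+799}$, compatible with these isomorphisms. The components of the actions of $A$ define $\pi:A\to H$.

\emph{Step 3: separating positions.} Let $I$ and $I'$ be intervals of at most $606$ integers which are disjoint modulo $d$. We claim that $\ann V[I']$ acts non-trivially on any $80$ consecutive layers of $V[I]$. Otherwise, let $v$ be a basis vector in the top of this subquotient, at a vertex $z$. Choose a pair in $V[I']^2$ whose entries span $V[I']e_z$. The submodule generated by this pair maps onto $vA$. So $vA$ and $V[I']$ have a common subquotient with $40$ layers. Its interior layers give $i\sim j$ with $i\in I$ and $j\in I'$, which is a contradiction.

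Take at most three positions $a\in\Z/d$. Let $I_1,\dots,I_r$ be the components of the union of the intervals $[a-200,a+1]$, and put $U_s=V[I_s]$. For each $s$, apply the claim and Lemma \ref{ideals} to $U_s[30,109]$ and $U_s[111,190]$, using one of the other components for each. The product of the annihilators of the other modules then acts on $U_s$ with image containing $D(U_s/U_sJ^{30})\otimes U_sJ^{200}$. So the family $(U_sJ^{200})$ is tailed. It contains the layers at the chosen positions and at their successors.

Proposition \ref{tailed} now gives the list of kinds of vertices. In particular, for given vertices $y$ and $y'$, the degree one part of $\pi$ has at most two matrix coefficients on $e_yJe_{y'}$. They are independent, by the same proposition. So $J$ maps onto $\rr/\rr^2$, hence onto $\rr$. \qed

\subsection{Proof of Proposition \ref{normal}} \label{proofnormal}

\emph{Step 1: generators.} Put $K=\ker\pi\subset J$ and $M=K/(K\cap J^5)$. Then $M\oplus\rr^5$ is a subquotient of $A$. The bimodule $\rr^5$ is the sum of the cells $\Hom_k(E_i,E_j)$, indexed by the intervals $[i,j]$ with $5\leq j-i<800$, modulo translation by $d$. A set of intervals which is convex for inclusion gives a subquotient. Convex sets with no inclusion between them give a direct sum.

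For each position $i$, the cells with rows $i-1,i$ and columns $i+5,\dots,i+34$ anchor the dual of $E_i$, and the dual of the module with layers $E_{i-1},E_i$. If $0<i'-i\leq d/2$, then row $i$ with these columns, together with row $i'$ with columns $i'+35,\dots,i'+64$, anchors the family $(DE_i,DE_{i'})$. Right modules are anchored symmetrically.

For the compatibility condition of Subsection \ref{proofanchor}, we move the anchors. Let $j$ be a position of $S_y$, and let $\mathcal R$ be the set of at most two rows anchored on the left. Represent each $i\in\mathcal R$ by an integer with $j-i\in\mathopen]-d/2,d/2]$. Among the three disjoint ranges $[150,249]$, $[250,349]$ and $[350,449]$, choose one, $[c,c+99]$, containing no integer congruent to any of these $j-i$. Anchor $S_y$ by the cells $[a,j]$ with $c+69\leq j-a\leq c+98$. Shift the columns of the left anchors by $c+100$, so that their cells $[i,b]$ satisfy $c+105\leq b-i\leq c+164$. Such a cell is longer than $[a,j]$, and it contains a translate of $[a,j]$ only if $j-i$ is congruent to an integer in $[c+100,c+164]$. If this happens for some row, we instead keep the original short left anchors, with $b-i\leq64$. These lie in a translate of $[a,j]$ only if $j-i$ is congruent to an integer in $[5,c+98]$. The remaining case is that of two rows $i$, $i'$ with $5\leq j-i<c$ and $c+100\leq j-i'\leq c+164$, for suitable representatives. There we give row $i$ the columns $j+1,\dots,j+30$, and row $i'$ the columns $i'+5,\dots,i'+34$. In every case, there is no inclusion between different anchors. So Proposition \ref{anchor} and its dual apply.

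By part (c), the composition factors of $M$ are of the form $S_x\otimes S_y$ with $x$ and $y$ single. The quotient $N=(K+J^5)/(K^2+J^5)$ of $M$ is a bimodule over $\pi(A)$. In the quiver of $\pi(A)$, a single vertex has just one incoming and one outgoing arrow, joining consecutive positions, and these are not loops. So a non-split subquotient of $N$ of dimension $2$ would contradict part (b) or its dual. Hence $N$ is semisimple, that is,
\begin{equation} \label{JK}
JK+KJ\subset K^2+J^5.
\end{equation}
Choose elements $\beta\in e_xKe_y$ lifting a basis of $N$. By part (a) and its dual, at most one $\beta$ starts, and at most one ends, at each single vertex. Modulo $J^5$, the ideal $K$ is spanned by products of $\beta$'s.

We call \emph{arcs} the single vertices, the double vertices, and the pairs $\{x,x'\}$ of special vertices lying in the same $E_i$. For such a pair $u$, we put $e_u=e_x+e_{x'}$, $\varepsilon=e_x$ and $\eta=e_{x'}$. Choose a basis of each $E_i$ adapted to the idempotents, and let $v_i$ be the sum of its vectors. Let $\xi_i\in DE_i$ take the value $1$ on the basis vectors, except for the value $-1$ at $x'$. Choose $\alpha_i\in J$, lying between the arcs of $E_i$ and $E_{i+1}$, such that $\pi(\alpha_i)=\xi_i\otimes v_{i+1}$ in degree one. The $\alpha$'s and $\beta$'s are called \emph{letters}. Together with the idempotents, they generate $A$.

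\emph{Step 2: words.} A \emph{word} is a product of composable letters, with an optional factor $\varepsilon$ at each special arc that it meets, including at its ends. We allow words without letters. At a single or double arc, the passage $ab$ between two letters is \emph{straight} if $(a,b)=(\alpha_{i-1},\alpha_i)$ or both are $\beta$'s, and it is a \emph{turn} otherwise. At a special arc, $a\varepsilon b$ is straight and $ab$ is a turn. A word is straight if it has no turn. Each letter has at most one straight and at most one turning successor, and likewise for predecessors. The value of $\lambda$ on a closed word depends only on the associated \emph{cyclic word}.

We give weight $1$ to each $\alpha$ and weight $3$ to each $\beta$. A turn between two $\alpha$'s lies in $K$. A turn between an $\alpha$ and a $\beta$ lies in $K^2+J^5$, by \eqref{JK}. Hence
\begin{equation} \label{star}
\text{every turn is a linear combination of words of greater weight.}
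\end{equation}
As $J$ is nilpotent, the straight words span $A$.

A cyclic word is a \emph{triangle} if it has three letters and three turns. It then contains at most one $\beta$, so its weight is at most $5$. A cyclic word is \emph{removable} if it has exactly one turn, or exactly two turns enclosing a single letter. When $\ch k=2$, we exclude the words $aa$ with two turns. We will use the following observation.

\begin{itemize}
\item[($\dagger$)] Let $w$ be a cyclic word of weight at least $5$, with a turn, such that $\lambda(w)\neq0$. Suppose that $\lambda$ kills all heavier cyclic words with a turn. By \eqref{star}, any turn $ab$ of $w$ can be replaced by a heavier word so that the result is not killed by $\lambda$. The result is then straight. So every other turn of $w$ is adjacent to $a$ or $b$. As $w$ has at least three letters, it is a triangle or it is removable.
\end{itemize}

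\emph{Step 3: changing the letters.} We claim that the letters can be modified, keeping \eqref{star}, so that
\begin{equation} \label{norm}
\begin{gathered}
\text{$\lambda$ kills all removable words,}\\
\text{and all cyclic words of weight at least $6$ with a turn.}
\end{gathered}
\end{equation}
We use substitutions $a\mapsto a+t\kappa$, where $t\in k$ and $\kappa$ is a word parallel to $a$ and heavier than $a$. They preserve the filtration of $A$ by weight, and \eqref{star}. They also preserve $\pi(a)$ modulo $\rr^2$, so straight words with six $\alpha$'s stay non-zero. Hence, as soon as the second condition in \eqref{norm} holds, $\lambda$ is non-zero on some straight cyclic word in the $\alpha$'s. Such a word has at least $d$ letters. For an orbit of letters under straight succession, we call \emph{top word} its longest straight cyclic word not killed by $\lambda$, if there is one.

Among the finitely many words violating \eqref{norm}, take $w$ of maximal weight, and then with a maximal number of turns. By ($\dagger$), it is removable. Write $w=av$, where $a$ is the letter preceding the only turn, or a letter enclosed by the two turns. If $w=\alpha\beta$, we take $a=\beta$. The orbit of the letter following $a$ has a top word $\hat w$, which is heavier than $w$ and of weight at least $6$. This follows from ($\dagger$) if $w$ has weight at least $5$, and from the previous paragraph otherwise. Write $\hat w=\kappa v$. If $w$ has one turn, we take $\kappa$ beginning with $a$. Now substitute $a\mapsto a+t\kappa$.

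Let $w'$ be a cyclic word with a turn, at least as heavy as $w$. Replacing some of its letters $a$ by $\kappa$ gives words at least as heavy as $\hat w$. By maximality, $\lambda$ kills them unless they equal $\hat w$. If one of them does, then $w'$ has the same letters as $w$, and its turns are among those of $w$. For $w'=w$, exactly one replacement gives $\hat w$, except that there are two when $w=aa$ has two turns. In that case $\ch k\neq2$. So a suitable $t$ achieves $\lambda(w)=0$. Any new violation is lighter than $w$, or has the same weight and fewer turns. The claim follows by induction.

We deduce that, for a turn $ab$ and a straight word $v$,
\begin{equation} \label{pair}
\begin{gathered}
\lambda(abv)=0\text{ unless $abv$ is a triangle,}\\
\text{or $a=b$, $v$ has no letter and $\ch k=2$.}
\end{gathered}
\end{equation}
Indeed, by \eqref{norm}, the only remaining cases have three turns and consist of four or five $\alpha$'s. By ($\dagger$) and \eqref{norm}, $\lambda$ kills every cyclic word made of five $\alpha$'s which has a turn. For four letters $abcc'$, apply \eqref{star} to the turn $c'a$. The resulting words keep the turn $bc$. So $\lambda$ kills them, unless $c'a$ is replaced by one letter $\beta$. This is impossible, as $a$ does not end at a single arc.

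\emph{Step 4: relations.} If a letter $\beta$ lies in no top word, then $\lambda(\beta v)=0$ for all straight $v$, by \eqref{norm}. So $\beta=0$, and we delete it. The remaining $\beta$'s form disjoint oriented cycles. At each single arc $x$ outside them, we add a loop $\beta$ spanning $\soc P_x$. The letters and the loops $\eta$ now form a quiver $Q$ on the arcs, with two incoming and two outgoing arrows at each of them.

Let $f$ fix the loops $\eta$, which we declare special, and send each letter to its turning successor. One puncture $P$ consists of the $\alpha$'s and the $\eta$'s. The other punctures are the cycles of $\beta$'s. For a puncture $M$, let $m_M$ be the number of rounds of its top word. By \eqref{norm}, words of weight at least $6$ with a turn vanish in $A$. So, in a long path around $P$, replacing an interior factor $\eta=e_u-\varepsilon$ by $\varepsilon$ only changes the sign. It follows that $\lambda_M=\lambda(B_a)$, for $a\in M$, is non-zero, and that $g$-paths $p$ with $\theta(p)=1$ lie in $\soc A$.

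At a non-special arc, the elements $B_a/\lambda(B_a)$ and $B_{\bar a}/\lambda(B_{\bar a})$ are therefore equal. At a special arc, the two paths are $\eta p$ and $p\eta$ for the same $p\in\soc A$. They are equal, because $\soc A$ commutes with the idempotents.

For a letter $a$, put $\tau_a=\lambda(af(a)f^2(a))$ if $f^3(a)=a$, and $\tau_a=0$ otherwise. We declare $a$ filled if $\tau_a\neq0$. A filled $\beta$ is not in the socle, so $\theta(\beta)\leq1/2$. Moreover $\theta(\alpha_i)\leq1/d$, and letters fixed by $f$ are $\alpha$'s. So \eqref{adm} holds.

Let $a$ be filled, with $\bar a\in M$, and let $v$ be a straight word with at least one letter. By \eqref{norm} and the maximality of the top word, $\lambda(A_{\bar a}v)=\lambda_M$ if $v=f^2(a)$, and $\lambda(A_{\bar a}v)=0$ otherwise. At special arcs, we use here that $\varepsilon\eta=\eta\varepsilon=0$. Comparing with \eqref{pair}, we get, for every letter $a$,
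$$af(a)=\tau_a\lambda_M^{-1}A_{\bar a}+z_a\quad\text{with }z_a\in\soc A.$$
Now pair with words without letters. We find that $z_a=0$, except possibly in two cases.
\begin{itemize}
\item $f(a)=a$ and $\ch k=2$. Then $z_a=s_aB_a$ for some $s_a\in k$.
\item $a$ is filled and $\bar a$ is a loop $\beta$. Then $z_a=tB_a=t\,aA_{g(a)}$ for some $t\in k$. Replacing $f(a)$ by $f(a)-tA_{g(a)}$ removes $z_a$. The other relations are unchanged, since their new terms are long words with a turn, or are longer than the top word.
\end{itemize}

\emph{Step 5: coefficients.} We rescale $\lambda$ and the letters so that all non-zero $\tau_a$ and all $\lambda_M$ become $1$. The torus of rescalings acts on these numbers by the characters
$$\chi_T=\gamma+[a]+[f(a)]+[f^2(a)]\quad\text{and}\quad\chi_M=\gamma+m_M\sum_{a\in M\text{ ordinary}}[a].$$
Here $T\ni a$ is a filled face and $\gamma$ corresponds to $\lambda$. As $k^\times$ is divisible, it is enough to prove that these characters are linearly independent.

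Suppose that $\sum x_T\chi_T=\sum y_M\chi_M$. The coefficient of $[a]$ is constant on each puncture and on each face. Every non-special face contains an $\alpha$. So this coefficient is the same number $c$ for all letters. If $c\neq0$, then all letters are filled, and the coefficient of $\gamma$ gives $\sum_a1/3=\sum_a\theta(a)$. This contradicts \eqref{adm}. So $c=0$, and all $x_T$ and $y_M$ vanish.

We have obtained an admissible datum $\sigma$ such that (R1)--(R3) hold in $A$. Rewriting with (R2) increases $\theta$, and $g$-paths with $\theta>1$ vanish in $A$. So (R4) holds too, and $A$ is a quotient of $\Delta_\sigma$.

\emph{Step 6: dimension.} The same rewriting shows that $\Delta_\sigma$ is spanned by the following elements, where $p$ denotes a $g$-path beginning and ending with a letter:
\begin{itemize}
\item the idempotents $e_x$, for the vertices $x$ of $A$;
\item the elements $e_xpe_y$ with $\theta(p)<1$, where $x$ and $y$ belong to the arcs at the ends of $p$;
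\item one element $e_xp$ with $\theta(p)=1$ for each vertex $x$.
\end{itemize}
It is enough to prove that the corresponding elements of $A$ are independent. As only their number matters, we may use the letters satisfying \eqref{norm}.

A vanishing linear combination involves no idempotent. Suppose that it involves some $e_xpe_y$ with $\theta(p)<1$, and take $p$ of minimal length. Let $p'$ be the straight word completing $p$ to the top word. Multiply by $e_yp'e_x$ and apply $\lambda$. The chosen term gives a non-zero value. Any other term of the same puncture gives zero, by \eqref{norm} and the maximality of the top word. Terms of other punctures give zero or words mixing $\alpha$'s and $\beta$'s, which are removable or of weight at least $6$. Socle elements are killed by $p'$. This is a contradiction. Finally, the elements of the third kind are non-zero and lie in different $P_x$. So $A\cong\Delta_\sigma$. \qed

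\end{document}
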